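\documentclass{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ac}{ac}

\title{Eroding Satellites of Large Wrapping Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A satellite that wraps $w$ times around a companion knot $L$ is expected to need roughly $w^2$ times as many crossings as $L$.
The classical quadratic bound of Freedman and He is homological, and sees only the winding number and the genus.
We prove that, up to a universal constant, the crossing number of any satellite is at least $w^2$ times the triangulation complexity of $L$, and at least $w^2$ times the square root of the crossing number of $L$.
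The first bound is sharp in both factors.
The main tool is a move that we call erosion, which removes a satellite from the places where the companion exterior is complicated while lowering its wrapping number by at most two.
As applications, we bound the crossing number of a satellite below by $w^2$ times the hyperbolic volume of its companion, and show that crossing number is at most quadratic in asymptotic crossing number, in both cases up to universal constants.
\end{abstract}

\section{Introduction}

Let $V\subset S^3$ be a solid torus whose core is a non-trivial knot $L$, and let $K$ be a knot or link in $V$.
The \emph{wrapping number} $w$ is the least number of points in which $K$ meets a meridian disc of $V$.
When $w\geqslant1$, we call $K$ a \emph{satellite} with \emph{companion} $L$.
Running $w$ parallel strands along a minimal diagram of $L$ uses $w^2c(L)$ crossings, where $c$ denotes crossing number, and it is an old problem to decide how much better a satellite can do.
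Problem~1.67 in Kirby's list~\cite{Kirby} asks whether $c(K)\geqslant c(L)$, and Lackenby~\cite[Section~5.5]{LackenbySurvey} asks whether $c(K)\geqslant w^2c(L)$.

The difficulty is that a minimal diagram of $K$ need not display $V$ in any recognisable form.
Earlier work has dealt with this in several ways:
\begin{itemize}
\item Using normal surfaces, Lackenby~\cite{LackenbySatellite} proved that $c(K)\geqslant c(L)/10^{13}$. This bound does not grow with $w$.
\item Freedman and He~\cite{FreedmanHe} bounded $c(K)$ below in terms of the genus of $L$ times the square of the \emph{winding} number. However, the winding number can vanish when $w$ is large, and arbitrarily complicated knots can have genus one.
\item For adequate companions, polynomial invariants give quadratic bounds~\cite{JimenezPascual,KalfagianniMcConkey,Stoimenow}.
\item Ketchell~\cite{Ketchell} has recently proved lower bounds on crossing number and arc index that involve both the companion and the wrapping number.
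\end{itemize}
There is a parallel story for the \emph{triangulation complexity} $\Delta(L)$, the least number of tetrahedra in an ideal triangulation of the exterior of $L$.
By crushing a companion torus, Burton, de~Paiva, He and Hui~\cite{BdPHH} showed that $\Delta(L)<\Delta(K)$ for a satellite knot $K$ whenever $L$ has anannular exterior.

In this paper we obtain the expected factor of $w^2$, with no assumption on the companion or on the pattern.
To be precise, there is a universal constant $\varepsilon>0$ for which the following two theorems hold.

\begin{theorem}\label{thm:complexity}
If $K$ is a satellite knot or link with companion $L$ and wrapping number $w$, then
\[ c(K)\geqslant\varepsilon\, w^2\,\Delta(L). \]
\end{theorem}

\begin{theorem}\label{thm:crossing}
If $K$ is a satellite knot or link with companion $L$ and wrapping number $w$, then
\[ c(K)\geqslant\varepsilon\, w^2\sqrt{c(L)}. \]
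\end{theorem}

To our knowledge, these are the first bounds for arbitrary companions that are quadratic in the wrapping number and tend to infinity with $c(L)$.
The exponent of $w$ is optimal in both theorems, and so is the exponent of $\Delta(L)$ in Theorem~\ref{thm:complexity}.
We do \emph{not} prove that $c(K)\geqslant\varepsilon w^2c(L)$ in general.
Theorem~\ref{thm:complexity} gives a bound of this form for any family of companions whose triangulation complexity is comparable to their crossing number.

The two factors of $w$ have different sources.
We divide the projection sphere into polygons, erect a vertical wall over each edge, and normalise $\partial V$.
The exterior of $L$ is then an $I$-bundle except near certain \emph{exposed} walls.
In Section~\ref{sec:erosion}, we replace $K$ with a graph that misses every exposed wall and meets no new wall, and whose wrapping number is smaller by at most two.
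We can do this $w/4$ times, so at some stage only a fraction $4/w$ of the walls are exposed.
In Section~\ref{sec:spine}, we gain the second factor by using polygons with about $w$ sides that each contain about $w^2$ crossings.
This gives a small spine for the exterior of $L$, and proves Theorem~\ref{thm:complexity}.
In Section~\ref{sec:diagram}, we turn this spine into a diagram and prove Theorem~\ref{thm:crossing}.
Section~\ref{sec:applications} contains applications.

Several ingredients come from earlier work.
Discarding the parallel regions of a normal surface is the idea behind crushing~\cite{BdPHH,JacoRubinstein}, Matveev's cutting arguments~\cite{Matveev}, and Lackenby's parallelity bundles~\cite{LackenbySatellite}.
Planar separators have been played against essential surfaces in work on the tree-width of knot diagrams~\cite{dMPSS,LunelDeMesmay}.
Section~\ref{sec:diagram} discards inessential saddles in the manner of Schultens~\cite{Schultens}, and follows a graph along a sweepout in the spirit of Lackenby and Purcell~\cite{LackenbyPurcell}.
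Erosion itself was suggested by Perelman's estimate for the area of a disc under Ricci flow and curve shortening~\cite{Perelman}, although our arguments use no analysis.

\section{Preliminaries}\label{sec:prelims}

Throughout, all objects are in general position, and all constants implied by $O(\cdot)$ are universal.
The letter $V$ always denotes a solid torus in $S^3$ whose core has the knot type of $L$.
We write $T=\partial V$, and write $M$ for the closure of $S^3-V$.
For a finite graph $\Gamma$ in the interior of $V$, the \textbf{wrapping number} $w(\Gamma,V)$ is the least number of points in which $\Gamma$ meets a meridian disc that avoids its vertices.
Links count as graphs.

\subsection{Curves on the companion torus}

\begin{lemma}\label{lem:disc}
Let $D\subset S^3$ be an embedded disc whose boundary is an essential curve in $T$.
Then $\partial D$ is a meridian, and $|D\cap\Gamma|\geqslant w(\Gamma,V)$.
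In particular, a sphere that meets $\Gamma$ in fewer than $w(\Gamma,V)$ points meets $T$ only in inessential curves.
\end{lemma}

\begin{proof}
Pass to the subdisc bounded by a curve of $D\cap T$ that is innermost among those essential in $T$.
Remove the remaining curves by swapping subdiscs with discs parallel to $T$; this adds no intersections with $\Gamma$.
The result is a compression disc for $T$, which lies in $V$ because $L$ is non-trivial.
Its boundary is a meridian, and is equal to or disjoint from $\partial D$.
\end{proof}

Call a subset $X\subset S^3$ \textbf{null} if every loop in $T\cap X$ is null-homotopic in $T$.

\begin{lemma}\label{lem:handle}
Let $F\subset T$ be obtained from a null subsurface by attaching one handle.
If every boundary curve of $F$ is inessential in $T$, then $F$ is null.
\end{lemma}

\begin{proof}
A subsurface with inessential boundary either lies in a union of disjoint discs, or contains the complement of such a union.
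In the second case it carries all of $H_1(T)\cong\mathbb{Z}^2$.
But one handle raises the rank of the image in $H_1(T)$ by at most one.
\end{proof}

\subsection{Walls, columns and sweepouts}\label{subsec:sweep}

View $S^3$ as the union of $S^2\times[0,1]$ with a northern and a southern \textbf{polar ball}.
We keep $T$ and $\Gamma$ inside $S^2\times(0,1)$.
A \textbf{polygonal decomposition} $Q$ is a cell decomposition of $S^2$ whose faces are embedded polygons; let $d(Q)$ be the largest number of sides of a face.
The products of the vertices, edges and faces with $[0,1]$ are called \textbf{lines}, \textbf{walls} and \textbf{columns}.
The \textbf{side} of a column is the union of its walls.
For a set $A$ of faces, let $|\partial A|$ be the number of edges that have a face of $A$ on exactly one side.

In each column, fix a collar of the side, and call the far end of this collar the \textbf{inner annulus}.
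A graph is \textbf{combed} if it meets each column in a subgraph of the inner annulus together with some fibres of the collar, which we call \textbf{legs}.

Any ordering of the faces determines a sweepout of $S^3$, as follows.
Let $A_i$ consist of the first $i$ faces, and let $U_i$ be a thin neighbourhood of the union of the northern ball and the columns over $A_i$.
To enlarge $U_{i-1}$ to $U_i$, push a thin tube from the northern ball down the middle of the $i$th column, widen it until it reaches the inner annulus, and then widen it across the collar so that it merges with $U_{i-1}$.
If we tilt the vertical surfaces slightly, then the region swept out at each moment is bounded by the graph of a function on $S^2$.
These spheres are the level sets of a function $h:S^3\to\mathbb{R}$ with two critical points.
Each inner annulus lies in a level set, and $h$ has one critical point on each arc formed by two legs meeting at a wall.

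\begin{observation}\label{obs:sweep}
Suppose $\Gamma$ is combed, meets each wall at most once, and meets each inner annulus in disjoint stars with one ray for each leg.
Perturb the stars so that $h$ increases along their rays.
Then each level sphere between $\partial U_{i-1}$ and $\partial U_i$ meets $\Gamma$ in at most $|\partial A_{i-1}|+d(Q)$ points.
\end{observation}

\subsection{Planar separators}

We need two consequences of the planar separator theorem.
Part~(a) is the bounded-degree form of Frederickson's $r$-divisions~\cite{Frederickson}, and part~(b) is the cutwidth bound of Djidjev and Vrt'o~\cite{DjidjevVrto}.
Multiple edges can be handled by subdividing them.

\begin{theorem}\label{thm:separators}
Let $G$ be a planar graph with $n$ vertices.
\begin{enumerate}[(a)]
\item If $G$ has maximum degree at most $4$, then for each $r\geqslant1$ its vertices can be partitioned into sets of size $O(r)$, so that $O(\sqrt r)$ edges leave each set and $O(n/\sqrt r)$ edges join different sets in total.
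\item The vertices of $G$ can be ordered so that $O\bigl(\sqrt{\sum_v\deg(v)^2}\bigr)$ edges leave each initial segment.
\end{enumerate}
\end{theorem}

\section{Eroding graphs in a companion solid torus}\label{sec:erosion}

Fix a polygonal decomposition $Q$, and write $d=d(Q)$.

\subsection{Tight configurations}

\begin{definitions}
The pair $(\Gamma,V)$ is a \textbf{configuration} on $Q$ if $\Gamma$ misses the lines and meets each wall at most once, and every column is null.
A point where $\Gamma$ meets a wall is a \textbf{puncture}.
We place no condition on $\Gamma$ inside the columns.

An arc in which $T$ meets a wall is \textbf{returning} if both its ends lie on the same line.
A configuration is \textbf{tight} if $T$ meets each column in discs and each wall in arcs, and every returning arc cuts off from its wall a disc containing a puncture.
\end{definitions}

\begin{lemma}\label{lem:tight}
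A configuration with $w(\Gamma,V)>d$ is ambient isotopic to a tight configuration that punctures no new walls.
\end{lemma}

\begin{proof}
Among the isotopic configurations that puncture no new walls, minimise first the number of points in which $T$ meets the lines, and then the number of closed curves in which it meets the walls.

Suppose $T$ meets a column $B$ in a component other than a disc.
Since $B$ is a ball, there is a disc $E$ in its interior with $E\cap T=\partial E$, such that $\partial E$ bounds no disc in $T\cap B$.
Since $B$ is null, $\partial E$ does bound a disc $D\subset T$, and $D$ must cross $\partial B$.
The sphere $E\cup D$ lies in $V$ or in $M$, and bounds a ball there.
Squeeze this ball, together with any part of $\Gamma$ that it contains, into a thin collar of $E$.
This replaces $D$ with a copy of $E$.
It punctures no new wall, keeps every column null, and contradicts minimality.
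So $T$ meets each column in discs.
It follows that $T$ meets no wall in a closed curve, since such a curve would lie on a sphere component of $T$.

Now suppose some returning arc cuts off a disc with no puncture.
Isotope $T$ across an innermost such disc, which removes two points from a line.
In each column, the surface is either unchanged up to homeomorphism or gains a single band.
The boundary of the column meets $\Gamma$ in at most $d$ points, so the column is still null by Lemmas~\ref{lem:disc} and~\ref{lem:handle}.
This again contradicts minimality.
\end{proof}

Consider a tight configuration, and let $\Sigma=T\cup(S^2\times\{0,1\})$.
This surface cuts the lines into \textbf{segments}, the walls into discs that we call \textbf{pieces}, and the columns into balls that we call \textbf{tiles}.
A piece is a \textbf{tip}, a \textbf{strip} or a \textbf{fork} according as it contains one, two or three segments.
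A wall has at most one puncture, so its returning arcs are nested.
There are therefore only two kinds of wall:
\begin{itemize}
\item If the wall has no returning arcs, then all of its pieces are strips.
\item Otherwise it has one tip, which contains the puncture, and one fork, which lies just outside the outermost returning arc. All of its other pieces are strips.
\end{itemize}
Call a wall \textbf{exposed} if it has a fork that lies in $M$.
Note that exposed walls are punctured, and that every tip lies in $V$.

A tile $P$ meets the side of its column in a connected planar surface, made of pieces glued along segments.
Let $\Lambda_P\subset\partial P$ be the dual graph, with one vertex in each piece and one edge crossing each segment.
We choose these graphs to agree on the two sides of each wall, and place the vertex of a punctured piece at its puncture.
Each component of $\partial P-\Lambda_P$ is a disc containing exactly one of the discs of $\Sigma\cap P$.
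Hence the complement in $P$ of the cone on $\Lambda_P$ is a collar on these discs.

\subsection{The erosion move}

Let $Z$ be the union of the cones on $\Lambda_P$ over all tiles $P\subset V$.
Then $V-Z$ consists of a collar on $T$ and at most two open balls.
Through each piece in $V$ runs an arc of $Z$ joining two cone points.
One, two or three sheets of $Z$ meet along this arc, according as the piece is a tip, a strip or a fork.
Away from these arcs, $Z$ is a surface.
Define two graphs in $Z$:
\begin{itemize}
\item $\Gamma^\circ$ is the union of the arcs through the tips and the punctured strips;
\item $\Gamma'$ is the union of the arcs through the forks in $V$ and the punctured strips.
\end{itemize}
We say that $\Gamma'$ is obtained from $\Gamma$ by \textbf{erosion}.
By our description of the walls, $(\Gamma',V)$ is a configuration, and its punctured walls are exactly the punctured walls of $\Gamma$ that are not exposed.

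\begin{lemma}\label{lem:erosion}
We have $w(\Gamma^\circ,V)\geqslant w(\Gamma,V)$ and $w(\Gamma',V)\geqslant w(\Gamma^\circ,V)-2$.
\end{lemma}

\begin{proof}
In each tile, $\Gamma^\circ$ is the cone on the punctures.
By a radial isotopy of each tile, we can make $\Gamma$ agree with $\Gamma^\circ$ outside arbitrarily small neighbourhoods of the cone points.
This proves the first inequality.

For the second, let $D$ be a meridian disc realising $w(\Gamma',V)$, transverse to $Z$ and missing the cone points.
Let $N$ be a thin regular neighbourhood of $Z$.
Each component of $D\cap N$ is a planar surface that thickens a component of the graph $D\cap Z$.
Some curve of $D\cap\partial N$ is essential in $\partial N$, since otherwise $\partial D$ would be null-homotopic in the collar on $T$.
Let $\gamma$ be such a curve that is innermost in $D$.

The region of $D-\partial N$ just inside $\gamma$ has all its other boundary curves inessential.
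It lies in $N$, since otherwise $\gamma$ would be null-homotopic outside $N$.
Cap off its other boundary curves with disjoint discs just outside $N$, and extend $\gamma$ through the collar to $T$.
This gives a meridian disc $D'$ such that $D'\cap Z$ is a single component of $D\cap Z$.

Suppose $D'$ meets the arcs through tips, punctured strips and forks in $a$, $s$ and $b$ points respectively.
The connected graph $D'\cap Z$ has $a$ vertices of degree one and $b$ of degree three, so its Euler characteristic is $(a-b)/2\leqslant1$.
Therefore
\[ w(\Gamma^\circ,V)\leqslant a+s\leqslant b+s+2\leqslant|D\cap\Gamma'|+2.\qedhere \]
\end{proof}

\begin{proposition}\label{prop:erode}
Suppose $Q$ has $e$ edges and carries a configuration with wrapping number $w\geqslant2d$.
Then $Q$ carries a tight configuration with wrapping number greater than $w/2$ and at most $4e/w$ exposed walls.
\end{proposition}

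\begin{proof}
Alternately tighten and erode.
After $j<w/4$ erosions, the wrapping number is at least $w-2j>w/2\geqslant d$, so Lemma~\ref{lem:tight} still applies.
We obtain at least $w/4$ tight configurations.
A wall that is exposed in one of them is unpunctured in all later ones, and so is never exposed again.
Hence one of them has at most $4e/w$ exposed walls.
\end{proof}

\section{Small spines for companion exteriors}\label{sec:spine}

Let $K\subset V$ be a satellite with wrapping number $w$.
We begin with two reductions, neither of which increases the ratio $c(K)/w^2$.
First, we may assume that $w$ exceeds any fixed constant $w_0$, by replacing $K$ with $w_0$ parallel copies drawn along a minimal diagram.
Second, we may assume that $K$ is non-split.
Indeed, by Lemma~\ref{lem:disc} a splitting sphere can be surgered off $T$; it then bounds a ball in $V$, and deleting the components in this ball does not change $w$.

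We fix this $K$ for Sections~\ref{sec:spine} and~\ref{sec:diagram}, and write $n=c(K)$.

\subsection{Merging crossings into large polygons}

\begin{lemma}\label{lem:polygons}
After an isotopy, $(K,V)$ is a configuration on a polygonal decomposition $Q$ that has $O(n/w)$ edges and satisfies $d(Q)\leqslant w/2$.
\end{lemma}

\begin{proof}
Position $K$ according to a minimal diagram.
This diagram is connected and has no nugatory crossings, so its dual is a polygonal decomposition $Q_0$ into $n$ squares, and $K$ meets each wall of $Q_0$ once.
Comb $K$ by pushing each overstrand into the upper half of an inner annulus, and each understrand into the lower half.

Apply Theorem~\ref{thm:separators}(a) to the diagram, with $r$ a sufficiently small multiple of $w^2$, and then apply Theorem~\ref{thm:separators}(b) to each part.
Provided $w_0$ is large enough, this partitions the squares so that:
\begin{itemize}
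\item $O(n/w)$ edges of $Q_0$ separate different parts; and
\item each part has an ordering whose initial segments $A_i$ all satisfy $|\partial A_i|\leqslant w/2$.
\end{itemize}
Splitting each part into its components preserves both properties, so we may assume that each part is connected across edges.

We claim that the union of the columns over a part $A$ is null.
Use a sweepout that begins with the given ordering of $A$.
By Observation~\ref{obs:sweep}, the level spheres up to $\partial U_{|A|}$ meet $K$ in at most $w/2+4<w$ points, so they meet $T$ only in inessential curves.
Applying Lemma~\ref{lem:handle} at each critical point of $h|T$ shows that $U_{|A|}$ is null.

It remains to fill in the holes of the parts.
The complement in $S^2$ of a thin neighbourhood of $A$ consists of discs, one for each component of the remaining squares.
For each such disc $E$, the sphere $\partial(E\times[0,1])$ meets $K$ in at most $w/2$ points, so it meets $T$ in inessential curves.
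All of these curves together cut $T$ into planar surfaces and one surface of genus one.
As $A$ is null, the surface of genus one lies over one of the discs, say $E_0$.
Let $\widehat A$ be the set of squares that miss $E_0$.
Then $\widehat A$ is a union of parts, its columns form a null set, $|\partial\widehat A|\leqslant|\partial A|$, and both $\widehat A$ and its complement are connected.
Merge the parts in $\widehat A$ into one.

Repeat this until every part has connected complement.
Each part is then bounded by a simple cycle of length at most $w/2$.
Take the parts as the faces of $Q$, and the edges of $Q_0$ that separate them as its edges.
\end{proof}

\subsection{Building the spine}\label{subsec:spine}

By Lemma~\ref{lem:polygons} and Proposition~\ref{prop:erode}, there is a tight configuration $(\Gamma,V)$ on $Q$ with $w(\Gamma,V)>w/2$, whose number $m$ of exposed walls satisfies
\begin{equation}\label{eq:m}
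m=O(n/w^2).
\end{equation}
We may assume that $T$ is a product in the collar of the side of each column.

For a tile $P\subset M$, the graph $\Lambda_P$ has no vertices of degree one.
If $P$ meets no fork, then $\Lambda_P$ is a circle, and we take a disc in $P$ spanning it.
Otherwise, we take the product of $\Lambda_P$ with the collar fibres, together with a sphere parallel to $\partial P$ that contains the copy of $\Lambda_P$ in the inner annulus.
Let $Y$ be the union of these sets over all tiles in $M$.
Then $Y$ is a simple spine of $M$ minus finitely many balls.
Its singular graph $G$ is combed and $4$-valent, with one vertex on each side of each exposed wall.
So $G$ has $2m$ vertices and $4m$ edges.

If $m$ were zero, then $Y$ would be a closed surface in $S^3$, and its neighbourhood would be a product.
This is impossible, since the boundary of that neighbourhood has exactly one torus component.
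Hence $m\geqslant1$, and~\eqref{eq:m} gives $w=O(\sqrt n)$.

Call the components of $Y-G$ the \textbf{strata}.
There are at most $12m$ strata, each of Euler characteristic at most one, and
\begin{equation}\label{eq:chi}
\sum_{\text{strata }F}\chi(F)=\chi(Y)-\chi(G)\geqslant0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
By~\eqref{eq:chi} and the bound on the number of strata, we can cut the strata into discs along $O(m)$ arcs.
This gives $Y$ a cell structure with $O(m)$ cells and $O(m)$ incidences between them.
Thickening these cells to handles and subdividing, we triangulate a regular neighbourhood of $Y$ with $O(m)$ tetrahedra.
Coning off its boundary components gives a triangulation of $M$ with one ideal vertex and $O(m)$ internal vertices.
Each internal vertex can be merged into the ideal vertex at the cost of two tetrahedra, by inserting a pillow with a pre-drilled tube~\cite{Weeks}.
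Hence $\Delta(L)=O(m)=O(n/w^2)$.
\end{proof}

\section{From spines to diagrams}\label{sec:diagram}

A small spine does not by itself give a small diagram: the torus knots whose parameters are consecutive Fibonacci numbers have crossing number exponential in their triangulation complexity.
Our spine has the extra property that its singular graph is combed.
We use this to cut the exterior along planar surfaces into few simple blocks, and then draw $L$ one block at a time.

\subsection{Slicing the exterior}

Let $\mathcal N$ be a thin regular neighbourhood of $Y$.
Isotoping $T$ in the complement of $\Gamma$, we may assume that the closure of $S^3-\mathcal N$ consists of $V$ and some balls.

A \textbf{slice} is a connected planar surface properly embedded in $\mathcal N$, together with a system of disjoint arcs that cut it into discs.
Parallel and trivial arcs are allowed.
Disjoint slices cut $\mathcal N$ into \textbf{blocks}.
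A block is \textbf{trivial} if it is a product that carries the slice at one end, with its arcs, to the slice at the other.
A block is \textbf{elementary} if it is the trace of one of the following moves or their inverses:
\begin{enumerate}[(i)]
\item adding an arc to a slice;
\item attaching a band to one slice or between two slices, and adding its co-core as an arc;
\item removing a disc from the interior of a slice, and adding an arc from the new boundary curve to an old one;
\item creating a new slice that is a disc with no arcs.
\end{enumerate}

\begin{lemma}\label{lem:slices}
There are disjoint slices that cut $\mathcal N$ into trivial blocks and $O(m)$ elementary blocks.
Every boundary curve of a slice is either a meridian of $T$ or inessential in $\partial\mathcal N$, and each slice has at most $k$ meridians, where $k=O(\sqrt n/w)$.
\end{lemma}

\begin{proof}
The graph dual to $Q$ has $O(n/w)$ edges and maximum degree at most $w/2$, so the squares of its degrees sum to $O(n)$.
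By Theorem~\ref{thm:separators}(b), we can order the faces so that $|\partial A_i|=O(\sqrt n)$ for all $i$.
Let $h$ be the resulting sweepout.

Replace $\Gamma$ with $\Gamma^\circ$, which has wrapping number greater than $w/2$ by Lemma~\ref{lem:erosion}.
Each tile meets its inner annulus in a connected surface, so we can isotope the cones of $\Gamma^\circ$ within their tiles to stars with legs.
By Observation~\ref{obs:sweep}, every level sphere now meets $\Gamma^\circ$ in $O(\sqrt n)$ points.
Let $F$ be a component of the intersection of $\mathcal N$ with a level sphere.
The boundary curves of $F$ bound disjoint discs in this sphere.
By Lemma~\ref{lem:disc}, each curve that is essential in $T$ is a meridian whose disc meets $\Gamma^\circ$ more than $w/2$ times.
So $F$ has $O(\sqrt n/w)$ meridians.
This holds for any sufficiently thin $\mathcal N$, even after a small perturbation of $Y$.

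Each edge of $G$ either consists of two legs or lies in a level set.
We can therefore perturb $Y$ so that $h$ has at most one critical point in each edge of $G$, and is otherwise generic on $Y$.
Call these critical points and the vertices of $G$ \emph{singular events}; there are $O(m)$ of them.
The other critical points of $h|Y$ are extrema and saddles in the strata, and we have no bound on their number.

Cut $Y$ along one regular level between each pair of consecutive critical values.
Then undo every cut along a level circle that bounds a disc in a stratum.
Such discs are nested or disjoint, so the effect is to attach the maximal ones to the adjacent components.
This absorbs all the extrema.
Moreover, a component that contained a saddle becomes a product if a disc is attached to it.
Each resulting component of $Y$ is thus a product, or contains a singular event, or contains a single surviving saddle.

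To count the surviving saddles, give each part $R$ into which the strata have been cut the weight $\chi(R)-\frac12a(R)$, where $a(R)$ is the number of level arcs in $\partial R$.
These weights sum to the left side of~\eqref{eq:chi}, which is non-negative.
A product contributes $0$, a surviving saddle contributes $-1$, and a singular event contributes $O(1)$.
Hence $O(m)$ saddles survive.

The components of the remaining level graphs thicken to planar surfaces in $\mathcal N$.
Make these into slices by taking one arc across each edge or circle.
The products give trivial blocks.
Each of the other $O(m)$ blocks is a product outside a small ball about its critical point, apart from boundedly many attached thickened discs.
Inside the ball it follows one of finitely many local models.

We subdivide such a block as follows.
First, add arcs where the slices cross the boundary of the ball.
Next, cut along further levels so as to separate the boundedly many critical points of $h|\partial\mathcal N$ in the ball; each of these gives a move of type (ii), (iii) or (iv).
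Between these moves, adjust the arcs inside the ball by moves of type~(i).
This is possible because any two arc systems are related by such moves~\cite{Hatcher}, and it takes boundedly many moves because there are finitely many models.
Finally, each attached thickened disc is the trace of a move of type~(iv) and a move of type~(iii), using slices with inessential boundary.
\end{proof}

\subsection{Tangles and trees}

Let $B$ be a ball containing a tangle with at most $k$ endpoints.
A \textbf{diagram} of the tangle is obtained by isotoping it into a collar of $\partial B$ and projecting to $\partial B$.
For a tree $\tau\subset\partial B$ whose vertices include the endpoints, let $x(B,\tau)$ be the least number of crossings in a diagram that meets $\tau$ only at its endpoints.
Such a diagram lies in the disc obtained by cutting $\partial B$ along $\tau$.
We can always shrink it into a small \textbf{box} that is joined to the boundary of this disc by radial strands.

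\begin{lemma}\label{lem:tree}
\begin{enumerate}[(a)]
\item If a diagram with $x$ crossings passes across $\tau$ at $q$ points, then $x(B,\tau)\leqslant x+q(k+2q)$.
\item If $\tau'$ is a tree obtained from $\tau$ by adding one edge and deleting another, then $x(B,\tau')\leqslant x(B,\tau)+3k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), remove the $q$ short arcs that pass across $\tau$, and shrink the rest of the diagram into a box with at most $k+2q$ radial strands.
Push the short arcs through the centre of $B$.
They become disjoint chords of the disc that lie beneath everything else.
Each chord can be drawn to miss the box and to cross each radial strand at most once.

For (b), take a diagram realising $x(B,\tau)$, and shrink it into a box that misses the new edge.
This edge is a chord of the disc, so we may assume that it meets each of the radial strands at most once.
Now apply (a) with $q\leqslant k$.
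\end{proof}

\subsection{Assembling the diagram}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
The boundary curves of the slices in Lemma~\ref{lem:slices} bound disjoint discs outside $\mathcal N$, which we call \emph{caps}.
These curves cut $\partial\mathcal N$ into planar surfaces, so the caps cut $V$ and the other complementary components into balls.
Choose the core $L$ to pass once through the centre of each meridional cap, to miss the other caps, and to meet each of these balls in at most one unknotted arc.

Each slice together with its caps forms a sphere.
This sphere carries a connected graph, with a vertex at the centre of each cap and an edge for each arc, and $L$ meets the sphere in at most $k$ of the vertices.
The spheres are disjoint, and cut $S^3$ into one region for each block.

Choose one sphere $S_0$ as a root.
Each region has one \emph{outer} boundary sphere, which is the one nearest to $S_0$, and at most two \emph{inner} boundary spheres.
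Each of these spheres bounds a ball on the side away from the root (for $S_0$ itself, take the side containing the region).
Working away from the root, we will choose a spanning tree in the graph on each sphere.
Write $x(S)$ for the quantity $x(B,\tau)$ determined by the ball and the tree of a sphere $S$.
We claim that the trees can be chosen so that each region satisfies
\begin{equation}\label{eq:step}
x(\text{outer sphere})\leqslant\sum x(\text{inner spheres})+O(k^2),
\end{equation}
with no error term when the block is trivial.

For a trivial block, use the same tree on both spheres.
For a move of type~(iv), the region is a ball that misses $L$; if this ball contains no inner sphere then the tangle is empty, and this is always so because the region has only one boundary sphere.
Three cases remain.

\emph{A move of type (i).}
The region is a product in which $L$ is vertical, and the two graphs differ by one edge.
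Use the same tree if possible.
Otherwise exchange one edge, and apply Lemma~\ref{lem:tree}(b).

\emph{A move of type (iii), or of type (ii) on one slice.}
A band attached to one slice has both feet on the same boundary curve, since slices are planar.
So in either case the region is a product, and one graph is obtained from the other by contracting an edge $e$ with distinct ends.
The knot is vertical except for at most one unknotted arc near $e$.
After at most one application of Lemma~\ref{lem:tree}(b), we can use two trees that are related by contracting $e$.
Transfer the diagram from the inner sphere by contracting or expanding $e$, and draw the extra arc alongside $e$.
This creates no crossings, and the result passes across the tree at most once.
Now apply Lemma~\ref{lem:tree}(a).

\emph{A move of type (ii) joining two slices.}
The region has three boundary spheres $S_1$, $S_2$ and $S$, where $S$ comes from the joined slice.
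The co-core of the band gives a loop in the graph on $S$, based at a vertex $v$.
This loop divides $S$ into discs $W_1$ and $W_2$, where $W_i$ is parallel to $S_i$ minus a cap and carries the same graph as $S_i$.
The knot runs straight across these parallelisms, except for at most one unknotted arc near $v$.
Since $v$ separates the two graphs, we can choose trees $\tau_1$ and $\tau_2$ on $S_1$ and $S_2$ whose union at $v$ is the tree $\tau$ on $S$.
This is possible whichever of the three trees has already been chosen.

If $S$ is the outer sphere, draw the two inner diagrams side by side in $W_1$ and $W_2$.
If instead $S_1$ is the outer sphere, then its ball is obtained from the ball of $S$ by attaching the ball of $S_2$ along $W_2$.
So we lay the diagram for $S_2$ on top of the diagram for $S$, and join them at their endpoints on $\tau_2$.
Both diagrams lie in the disc $S-\tau$, so after shrinking them into disjoint boxes they cross each other at most $k^2$ times.
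The case where $S_2$ is outer is symmetric.
In each case, the resulting diagram passes across the outer tree at most once, at $v$, and Lemma~\ref{lem:tree}(a) gives~\eqref{eq:step}.

Summing~\eqref{eq:step} over all regions gives diagrams for the tangles on the two sides of $S_0$, with $O(mk^2)$ crossings in total, that avoid the same tree.
Superimposing them adds at most $k^2$ crossings.
Hence
\[ c(L)=O(mk^2)=O\bigl((n/w^2)^2\bigr). \qedhere \]
\end{proof}

The square root in Theorem~\ref{thm:crossing} comes from this last section, where we allow every elementary block to move all $k$ strands past each other.
Removing it would require some control over how often this can really happen.

\section{Applications}\label{sec:applications}

\subsection{Application: hyperbolic companions}

Let $v_3$ be the volume of a regular ideal hyperbolic tetrahedron.
Straightening an ideal triangulation shows that $\vol(S^3-L)\leqslant v_3\Delta(L)$ for any hyperbolic knot $L$.
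Theorem~\ref{thm:complexity} therefore gives the following.

\begin{corollary}\label{cor:volume}
If $K$ is a satellite with wrapping number $w$ and hyperbolic companion $L$, then
\[ c(K)\geqslant\frac{\varepsilon}{v_3}\,w^2\vol(S^3-L). \]
\end{corollary}

In particular, if $\vol(S^3-L)\geqslant\delta\,c(L)$, then every satellite of $L$ satisfies $c(K)\geqslant(\varepsilon\delta/v_3)\,w^2c(L)$.
By Lackenby's volume bound~\cite{LackenbyVolume}, a single $\delta>0$ works for all hyperbolic alternating knots whose twist regions have bounded length.
Since $w$ parallel copies of $L$ can be drawn with $w^2c(L)$ crossings, these companions show that Theorem~\ref{thm:complexity} and Corollary~\ref{cor:volume} are sharp up to the constant.

\subsection{Application: asymptotic crossing number}

Freedman and He~\cite{FreedmanHe} introduced the asymptotic crossing number in connection with the energy of knotted flux tubes.
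They bounded it below in terms of genus, and conjectured that it equals the crossing number.
This invariant has several variants, and we use the one that counts all crossings:
\[ \ac(L)=\inf_K\frac{c(K)}{\omega(K)^2}, \]
where $K$ ranges over the knots in $V$ with non-zero winding number $\omega(K)$.
Taking $K=L$ shows that $\ac(L)\leqslant c(L)$.
Since the wrapping number is at least $|\omega(K)|$, Theorems~\ref{thm:complexity} and~\ref{thm:crossing} give the remaining inequalities below.

\begin{corollary}
Every non-trivial knot $L$ satisfies
\[ \varepsilon\,\Delta(L)\;\leqslant\;\ac(L)\;\leqslant\;c(L)\;\leqslant\;\varepsilon^{-2}\ac(L)^2. \]
\end{corollary}

\end{document}
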